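# Yang–Mills connections exist on every SO(3)-bundle over a generic four-manifold

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, for a generic smooth metric on any closed oriented four-manifold, every SU(2)-bundle and every SO(3)-bundle carries infinitely many irreducible Yang–Mills connections, with unbounded action and Morse index. No symmetry is assumed, and there is no condition on the topology of the manifold or of the bundle. The proof uses small changes of the metric to create many zeros of the curvature of an instanton, and glues bubbles of both orientations at such zeros. As applications, we obtain existence theorems for other structure groups and for the Yang–Mills theory of transitive, possibly non-integrable, Lie algebroids. We also show that generic existence fails for intransitive algebroids.

## 1. Introduction and main results

A connection $A$ on a principal bundle $P$ over a closed Riemannian manifold $(M,g)$ is *Yang–Mills* if it is a critical point of the action
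$$\mathcal S(A)=\int_M|F_A|^2\,\mathrm{vol}_g ,$$
that is, if $d_A^*F_A=0$. Grad [Gr] has extended this variational problem to Lie algebroids with a bundle of ideals $\mathfrak k$, and has solved it by Hodge theory in abelian examples. For nonabelian $\mathfrak k$, his theory inherits the existence problem of the classical one: does a given bundle carry a solution at all? To our knowledge, this is open in dimension four already for SU(2). We settle it for generic metrics.

### Overview of main results

Throughout, $M$ is a closed, connected, oriented smooth four-manifold. A Yang–Mills connection is *nondegenerate* if the Hessian of $\mathcal S$ has no kernel modulo gauge transformations.

**Theorem 1.** *Let $P\to M$ be an SO(3)-bundle and let $N>0$. The metrics for which $P$ carries an irreducible nondegenerate Yang–Mills connection $A$ with*
$$\|F_A^+\|^2>N,\qquad \|F_A^-\|^2>N,\qquad \operatorname{index}(A)>N$$
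*form an open and dense set in the $C^\infty$ topology.*

*Consequently, for a residual set of metrics, every SO(3)-bundle and every SU(2)-bundle over $M$ carries infinitely many gauge inequivalent irreducible Yang–Mills connections which are not local minima.*

**Corollary 2.** *For the same residual set of metrics, the following hold.*

1. *Let $G$ be compact, connected and nonabelian. If $\pi_1(G)$ or $H_1(M;\mathbb Z)$ is torsion-free, then every $G$-bundle over $M$ carries Yang–Mills connections of arbitrarily large action.*
2. *Consider a transitive Lie algebroid over $M$, integrable or not, with isotropy $\mathbb R^k\oplus\mathfrak{su}(2)$ and a positive definite ad-invariant metric on its isotropy bundle. Then the Euler–Lagrange conditions* (YM.I), (YM.II) *of* [Gr] *have solutions of arbitrarily large action.*

Transitivity cannot be dropped; see §5.3.

### Earlier work

Direct minimization produces a solution on a bundle with the same $w_2$ as $P$, but it may change the Pontryagin number [Se]. Taubes [T1, T3] constructed instantons when this number is large in absolute value. The remaining bundles need not carry instantons. An example is the charge one bundle over a flat torus [BvB].

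Non-minimal solutions were found by Sibner–Sibner–Uhlenbeck [SSU], Sadun–Segert [SS], Bor [Bo], Parker [Pa] and Wang [Wa]. These constructions use symmetries of special manifolds. In the opposite direction, Yin [Yi] and Waldron–Yin [WY] found obstructions to gluing instantons to anti-instantons.

### How are the obstructions overcome?

Inserting a small self-dual bubble at a point $y$ changes the energy, to leading order, by a linear function of $F^-(y)$ [T2]. One has to make this interaction critical in the parameters of the bubbles and in the moduli of the background. The second condition is the obstruction of [WY].

Our main observation is that a sufficiently degenerate zero of $F^-$ can be split, by a small change of the metric, into *arbitrarily many* double zeros. At a double zero, the interaction is automatically critical in the bubble parameters. With enough such zeros, a convexity theorem balances the background moduli as well. The resulting solution has very negative charge, but we can arrange for its $F^+$ to have a degenerate zero. Splitting that zero and inserting bubbles of the other orientation then gives the prescribed charge.

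Several ingredients come from elsewhere. The use of the metric as a parameter goes back to [FU], and approximation by fields of small instantons to [T1, Do]. A related finite-dimensional reduction appears in [IM], and the removal of degeneracy is in the spirit of [Wh].

## 2. Preliminaries

### 2.1. Yang–Mills pairs

Let $\mathfrak g=\operatorname{Im}\mathbb H$, normed so that the basic instanton has action $8\pi^2$, and let $\mathfrak k=\operatorname{ad}P$. SO(3)-bundles over $M$ are classified by $w_2$ and the *charge* $\kappa=-p_1/4$, and $w_2$ determines $\kappa$ modulo $\mathbb Z$ [DW]. We work with
$$\mathcal E(A)=\|F_A^-\|^2=\tfrac12\mathcal S(A)+4\pi^2\kappa .$$
The Yang–Mills equation is equivalent to $d_AF_A^-=0$, and also to $d_AF_A^+=0$. We abbreviate (anti-)self-dual to (A)SD. Every statement has a mirror version for the opposite orientation.

For a small section $h$ of $\operatorname{Hom}(\Lambda^-,\Lambda^+)$, let $g[h]$ be the metric with the volume form of $g$ whose ASD forms are the graph of $h$. Then
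$$\partial_h\mathcal E=2\int\langle F^+,hF^-\rangle.\tag{2.1}$$

A *pair* $(g,A)$ is a metric together with an irreducible Yang–Mills connection. Here irreducible means that $\mathfrak k$ has no nonzero parallel section. Let $H\subset\ker d_A^*$ be the kernel of the Hessian of $\mathcal E$ in Coulomb gauge.

**Definition 2.1.** A pair is *regular* if either $H=0$, or $A$ is ASD and $d_A^+$ is onto. It is *unfoldable* if

(a) the map $h\mapsto\partial_h\,d\mathcal E|_H$ is onto $H^*$, and

(b) it lies on a smooth curve of pairs along which the derivative of the Hessian is positive definite on $H$.

Fix $m\ge5$. At an unfoldable pair, choose a space of smooth sections which (a) maps isomorphically to $H^*$. For small $(h,\alpha)\in C^m\times H$, the implicit function theorem gives a small $\theta$ in this space and a small $a\in\ker d_A^*\cap H^\perp$ such that
$$(g[h+\theta],\;A+\alpha+a)\tag{2.2}$$
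is a pair. The solution is unique, and depends smoothly on $(h,\alpha)$ with values in $C^4$. At a regular pair the same holds with $\theta=0$, and the family is ASD if $A$ is. In both cases the derivative at the origin in a direction $h$ satisfies
$$|\dot\theta|\le C\|h\|_{L^1},\qquad \dot a=\mathbb G(h+\dot\theta),\tag{2.3}$$
where $\mathbb G$ is a pseudodifferential operator of order $-1$.

Let $Z(h,\alpha)$ be the Schur complement on $H$ of the Hessian of (2.2), restricted to $\ker d_A^*$. The pair (2.2) is nondegenerate exactly when $Z$ is invertible. A curve of symmetric matrices with positive definite derivative is invertible for all small nonzero times. Hence an unfoldable pair is a $C^\infty$ limit of nondegenerate pairs.

### 2.2. Closed forms and their jets

On $\mathbb R^4=\mathbb H$, with coordinates $x_0,\dots,x_3$ and $r=|x|$, let $\mathcal P_k$ be the space of closed ASD forms with homogeneous polynomial coefficients of degree $k$. A constant form $\rho\in\Lambda^\pm$ has the *dipole field*
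$$K_\rho=d\big(\iota_x\rho/2r^4\big)=r^{-4}(\rho-2\,dr\wedge\iota_{\partial_r}\rho).$$
For $x\ne0$, the map $\rho\mapsto K_\rho(x)$ is an isomorphism $\Lambda^\pm\to\Lambda^\mp$.

For a compactly supported smooth SD form $\psi$, let $T\psi$ be the unique ASD form in $L^4$ with $d(\psi+T\psi)=0$. Off the diagonal, the kernel of $T$ is a nonzero multiple of $K$. The adjoint $T^*$ is the mirror operator.

**Lemma 2.2.** (i) *The map $\partial_0:\mathcal P_k\to\mathcal P_{k-1}$ is onto.*

(ii) *Let $Y\subset\mathbb R^4$ be finite, and let $\Omega$ be a ball whose closure misses $Y$. The forms $T\psi$, with $\psi$ supported in $\Omega$, realize all jets along $Y$, of any fixed order, of closed ASD forms defined near $Y$. Equivalently, these jets are spanned by dipole fields centred in $\Omega$.*

*Proof.* (i) Write $u=dx_0\wedge E-*_3E$. Then $du=0$ means $\partial_0E=-\operatorname{curl}E$ and $\operatorname{div}E=0$. A preimage is given by $\int_0^{x_0}E+E_0$, where $E_0$ is a homogeneous polynomial field on $\mathbb R^3$ with $\operatorname{div}E_0=0$ and $\operatorname{curl}E_0=-E|_{x_0=0}$.

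(ii) Let $\omega$ be an ASD distribution supported on $Y$ which annihilates all these forms. Then $T^*\omega$ vanishes on $\Omega$ and is analytic off $Y$. So the closed current $\omega+T^*\omega$ is supported on $Y$. By exactness of the Koszul complex it equals $d\gamma$, with $\gamma$ supported on $Y$. Thus $\omega(u)=-\int d\gamma\wedge u=0$ for every closed ASD form $u$ near $Y$. ∎

Define $p\in\mathcal P_2\otimes\mathfrak g$ by its components $dx_0\wedge df-*_3df$, where $f$ runs through the harmonic cubics
$$x_1x_2x_3,\qquad\operatorname{Re}(x_1+ix_2)^3,\qquad\operatorname{Im}(x_1+ix_2)^3.$$
Then $\partial_0p=0$, and the three components are linearly independent where $x_1x_2\neq0$.

Now let $u$ be a $\mathfrak k$-valued ASD form on $M$, and choose frames of $TM$ and $P$ at a point $x$. When the metric varies, frames are taken to vary smoothly with it. For $k\le2$, let $J_ku$ be the orthogonal projection of $\nabla^ku(x)/k!$ to $\mathcal P_k\otimes\mathfrak g$. For $k\ge3$, let $J_ku$ be the projection to $\mathcal P_1\otimes\mathfrak g$ of the $(k-1)$st derivative of $\nabla u$ along the geodesic in the direction $\partial_0$. Set
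$$\mathcal J_R=(J_0,\dots,J_R),$$
and let $\mathcal W$ be its target. By Lemma 2.2(i), in the flat case each $J_k$ maps $\mathcal P_k\otimes\mathfrak g$ onto its target. The mirror objects are denoted $\mathcal J_R^+$ and $\mathcal W^+$.

**Definition 2.3.** A pair has an *$R$-special zero* of $F^-$ at $x$ if $\mathcal J_RF^-=(0,0,\delta p,0,\dots,0)$ for some $\delta>0$.

A finite set $Y$ is a *controlled zero set* of a regular pair if $F^-$ and $\nabla F^-$ vanish on $Y$, and the jets $(J_0F^-,J_1F^-,J_2F^-)$ at the points of $Y$ define a submersion on the space of nearby pairs.

If $d_Au=0$, then $\nabla u$ already lies in the parallel subbundle modelled on $\mathcal P_1\otimes\mathfrak g$. So at an $R$-special zero we have $F^-=\delta p+O(r^3)$, and along the $x_0$-axis of normal coordinates
$$F^-=O(r^{R+1}),\qquad\nabla F^-=O(r^R).\tag{2.4}$$

### 2.3. Instantons

Put $\eta=d\bar x\wedge dx\in\Lambda^-\otimes\mathfrak g$, $\hat x=x/r$, and $\vartheta=\hat x^{-1}d\hat x=\iota_x\eta/2r^2$. The basic SD instanton of scale $\lambda=\sqrt t$, in singular gauge, is
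$$\beta=\frac t{r^2+t}\,\vartheta,\qquad F_\beta=\frac{t}{(r^2+t)^2}\,\hat x^{-1}(dx\wedge d\bar x)\,\hat x=tK_\eta+O(t^2r^{-6}).$$
The $L^4$ solutions of $d_\beta^-a=0=d_\beta^*a$ decay like $r^{-3}$ and form an eight-dimensional space, by the index theorem [AHS]. They are the forms
$$\iota_XF_\beta,\qquad X=b+xq,\quad b,q\in\mathbb H.\tag{2.5}$$

Let $\mathcal O$ be the SO(3)-orbit of $\eta$. It spans $\Lambda^-\otimes\mathfrak g$ and has mean zero. Hence it *positively spans*: every vector is a nonnegative combination of its elements. We also write $\mathcal O\subset\Lambda^-\otimes\mathfrak k$ for the associated bundle over $M$.

Write $\eta=2\sum e_a\eta_a$, with $(e_a)=(i,j,k)$, and let $\mu=\sum\mu_{ab}e_a\eta_b$. The function $\langle\mu,\cdot\rangle$ on $\mathcal O$ is critical at $\eta$ with value zero exactly when $(\mu_{ab})$ is symmetric and traceless. Its Hessian is then a nonzero multiple of $(\mu_{ab})$. For such $\mu$ we have
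$$U_\mu:=\frac{r^2}{r^2+t}\,\mu,\qquad d_\beta U_\mu=0.\tag{2.6}$$
Indeed, the claim is that $2r^{-1}dr\wedge\mu+[\vartheta\wedge\mu]=0$. By left invariance it suffices to check this at $x=1$, where $\vartheta=\sum e_a\,dx_a$. There the coefficients are multiples of $\mu_{ab}-\mu_{ba}+\delta_{ab}\operatorname{tr}\mu$ and of $\sum\epsilon_{abc}\mu_{ab}$. Note that $U_\mu$ is smooth in the regular gauge.

We use two known results on ASD connections.

**(T1)** *For a dense set of metrics on $M$, and any prescribed $w_2$, there are regular ASD pairs of arbitrarily large charge.* This is Taubes' existence theorem [T1, T3] combined with the generic metrics theorem [FU], [DK, §4.3], [KM, §2].

**(T2)** *Let $(g,A)$ be a regular ASD pair, let $x\in M$, and let $I_s$ be a continuous family of framed ASD instantons on $\mathbb R^4$, parametrized by a closed disc. For small $\varepsilon$, gluing $I_s$ at $x$ at scale $\varepsilon$ gives a continuous family of regular ASD pairs for $g$, with the same $w_2$ and with the charges added. After dilating normal coordinates by $1/\varepsilon$, and in gauges continuous in $s$, these converge to $I_s$ in $C^\infty_{\rm loc}$ as $\varepsilon\to0$, uniformly in $s$.* See [T1] and [DK, §7.2].

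## 3. Zeros of the curvature

### 3.1. A first special zero

**Lemma 3.1.** *For every $R\ge2$, the pairs in* (T1) *can be chosen to have an $R$-special zero.*

*Proof.* Take jets at $0\in\mathbb R^4$. By Lemma 2.2, the vectors $\mathcal J_RK_\rho(\cdot-y)$, with $y\ne0$ and $\rho$ in the mirror of $\mathcal O$, positively span $\mathcal W$. Choose finitely many $(y_i,\rho_i)$ which do so. After a small displacement, the $y_i$ are distinct. The linear map
$$L(w)=\sum w_i\,\mathcal J_RK_{\rho_i}(\cdot-y_i)$$
is then onto, and vanishes at a vector $w^0$ with positive entries. Choose a small disc centred at $w^0$ which $L$ maps bijectively onto a neighbourhood of $0$.

Take ADHM data with diagonal entries $y_i$, scales $\sqrt{tw_i}$ and orientations $\rho_i$. For small $t$, the ADHM equations are solved by off-diagonal entries of size $O(t)$ [CWS]. The resulting instantons $I_{t,w}$ have curvature $t\sum w_iK_{\rho_i}(\cdot-y_i)+O(t^2)$ near $0$, in every $C^k$.

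Fix a small $t$ and apply (T2). On the disc, the rescaled jet of the glued curvature, divided by $t$, is uniformly close to $L$. By Brouwer's theorem it takes the value $(0,0,\delta p,0,\dots,0)$ for small $\delta>0$. ∎

### 3.2. Multiplying zeros

The point of the next result is that $R$ does not depend on $n$.

**Proposition 3.2.** *Let $m\ge5$ and $R=2m+4$. Let $(g,A)$ be a regular ASD pair or an unfoldable pair, with an $R$-special zero. For every $n$ there are regular pairs, arbitrarily close to $(g,A)$ in $C^m\times C^4$, with a controlled zero set of $n$ points. They are ASD in the first case and nondegenerate in the second.*

*Proof.* Write $u=F_A^-$, and use normal coordinates and radially parallel frames at the special zero. Let $Y=\{1,\dots,n\}$, viewed as a subset of the $x_0$-axis. Let $\Omega$ be a ball on whose closure $p$ has rank three.

As $h$ ranges over sections supported in $\Omega$, the form $hp$ ranges over all $\mathfrak g$-valued SD forms supported there. By Lemma 2.2, there is a finite-dimensional space $E$ of such $h$ on which
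$$h\longmapsto\big((J_0,J_1,J_2)\,T(hp)\big)_{y\in Y}\tag{3.1}$$
is onto. For $h\in E$ put $h_\varepsilon=h(\cdot/\varepsilon)$, and consider the pair (2.2) at $(h_\varepsilon,0)$. Let $\mathcal N_\varepsilon(h)$ be the collection of its jets $\varepsilon^{k-2}J_kF^-$, for $k\le2$, at the points of $\varepsilon Y$.

*The linearization.* We claim that $d\mathcal N_\varepsilon(0)$ converges to $\delta$ times (3.1). By (2.3),
$$\dot\theta=O(\varepsilon^4),\qquad|\nabla^k\dot a|\le C_k\,\varepsilon^4(r+\varepsilon)^{-3-k}.$$
The variation of $u$ as a 2-form is $v+(h_\varepsilon+\dot\theta)u$, where
$$v=d_A^-\dot a+(h_\varepsilon+\dot\theta)^*F_A^+$$
is ASD. In particular $\|v\|_{L^1}=O(\varepsilon^4|\log\varepsilon|)$. Differentiating $d_Au=0$ gives
$$d_A\big(v+(h_\varepsilon+\dot\theta)u\big)=-[\dot a\wedge u].\tag{3.2}$$
Since $|u|\le Cr^2$, we have $\|h_\varepsilon u\|_{L^4}=O(\varepsilon^3)$, and the right side of (3.2) is $O(\varepsilon^4)$ in $L^2\subset W^{-1,4}$. The operator $d_A$ has injective symbol on ASD forms, so
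$$\|v\|_{L^4}\le C\big(\|d_Av\|_{W^{-1,4}}+\|v\|_{L^1}\big)=O(\varepsilon^3).$$
Thus the forms with coefficients $\varepsilon^{-2}v(\varepsilon x)$ are bounded in $L^4$. By (3.2) and interior estimates, they subconverge in $C^\infty_{\rm loc}$ to an $L^4$ solution of $d(v_0+\delta hp)=0$. Hence $v_0=\delta\,T(hp)$. The variations of the connection and of the metric entering $J_k$ contribute $O(\varepsilon^2)$ to $d\mathcal N_\varepsilon(0)$. This proves the claim.

*Creating the zeros.* We have $\|h_\varepsilon\|_{C^m}\le C\varepsilon^{-m}|h|$. So on a ball of radius $c\varepsilon^m$ in $E$, the second derivative of $\mathcal N_\varepsilon$ is $O(\varepsilon^{-2-2m})$. By (2.4), the components of $\mathcal N_\varepsilon(0)$ with $k=0,1$ are $O(\varepsilon^{R-1})$.

Since $R-1>2m+2$, Newton's method gives a zero $h^\varepsilon=O(\varepsilon^{R-1})$ of these components. At this zero, $d\mathcal N_\varepsilon$ differs from $d\mathcal N_\varepsilon(0)$ by $O(\varepsilon)$, so it is still onto. The metric has changed by $O(\varepsilon^{R-1-m})$ in $C^m$. This settles the ASD case.

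*Nondegeneracy.* In the unfoldable case, let $(h_\sigma,\alpha_\sigma)$ be the coordinates in (2.2) of the curve from Definition 2.1. For fixed $\varepsilon$, extend $h^\varepsilon$ to a curve $h^\varepsilon(\sigma)$ in $E$ such that the pairs
$$\big(h_\sigma+h^\varepsilon(\sigma)_\varepsilon,\ \alpha_\sigma\big)$$
keep the double zeros. Its initial velocity $h'$ can be taken to be $O(\varepsilon^{-2})$.

By (2.3), $dZ_0(h'_\varepsilon)=O(\|h'_\varepsilon\|_{L^1})=O(\varepsilon^2)$. Moving the base point of $dZ$ from the origin to the initial point of this curve costs $O(\varepsilon^{R-1-m}\varepsilon^{-2-m})=O(\varepsilon)$. So the derivative of $Z$ along the new curve is still positive definite. The pairs with small $\sigma\ne0$ are therefore nondegenerate, and they have $\varepsilon Y$ as a controlled zero set. ∎

### 3.3. Zeros detect deformations

Let $(g,A)$ be a regular ASD pair and let $z\in M$. View $\omega\in(\mathcal W^+)^*$ as the distribution $\omega\circ\mathcal J_R^+$, supported at $z$. Let $\mathcal H$ be the space of $(b,\omega)$, with $b$ a $\mathfrak k$-valued distributional 1-form, such that
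$$d_A^*b=0,\qquad d_A^+b=\omega\circ\mathcal J_R^+ .$$
It contains $H$, and its dimension is
$$D=8\kappa-3(1-b_1+b^+)+\dim\mathcal W^+ .\tag{3.3}$$

Suppose that elements $\rho_y\in(\Lambda^-\otimes\mathfrak k)_y$ are given at finitely many points, and that the right side of the next formula vanishes on $\ker d_A^+$. Then
$$\langle u_\rho,d_A^+b\rangle=\sum_y\langle\rho_y,d_Ab(y)\rangle\qquad(b\text{ smooth})\tag{3.4}$$
defines an SD distribution $u_\rho$, which is smooth off these points. It is obtained from $\rho$ by a pseudodifferential operator with the principal symbol of $\pm T^*$. Hence, near $y$,
$$u_\rho=cK_{\rho_y}+O(r^{-3}),\qquad c\neq0.\tag{3.5}$$

**Proposition 3.3.** *Suppose that $F_A$ has rank three somewhere, and that $Y\not\ni z$ is a controlled zero set. After an arbitrarily $C^\infty$-small perturbation of the pair preserving these properties, the map*
$$\operatorname{ev}:\mathcal H\to\bigoplus_{y\in Y'}(\Lambda^-\otimes\mathfrak k)_y,\qquad(b,\omega)\mapsto(d_Ab(y))_y ,$$
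*is injective for every $Y'\subset Y$ with $D+1$ points.*

*Proof.* Injectivity is an open condition, so we may treat one $Y'$ at a time. Among nearby pairs with controlled zero set $Y$, choose one for which $\operatorname{ev}$ has maximal rank.

We may take its metric to be real analytic. Indeed, analytic metrics are dense, and the finitely many equations at $Y$ are cut out transversally, so they can be restored by analytic variations. Then $A$ is analytic in Coulomb gauges, and $F=F_A$ has rank three on a dense open set. Let $(b,\omega)\in\ker\operatorname{ev}$.

*Step 1: $b$ is pure gauge on an open set.* Let $\Omega$ be a ball disjoint from $Y\cup\{z\}$ on which $F$ has rank three. There we can write $d_Ab=BF$, with $B\in\operatorname{End}\mathfrak k$.

Let $c$ be a 1-form supported in $\Omega$. Following [Ur], the connection $A+sc$ is ASD for $g[h_s]$, where $h_s$ is defined by $F^+_{A+sc}=h_sF^-_{A+sc}$. This changes nothing outside $\Omega$, and $\dot hF=d_A^+c$. Extend $(b,\omega)$ to a curve $(b_s,\omega)$ in the corresponding spaces $\mathcal H$. Then $\dot b$ is smooth, and
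$$d_A^+\dot b=\dot h(d_Ab)-[c\wedge b]^+=\big(B\,d_Ac-[b\wedge c]\big)^+ .$$
Let $\rho\perp\operatorname{im}(\operatorname{ev})$. Maximality of the rank gives $\sum\langle\rho_y,d_A\dot b(y)\rangle=0$. By (3.4), and since $d_Au_\rho=0$ on $\Omega$, integration by parts gives
$$\int\big\langle u_\rho\wedge(\nabla B+\operatorname{ad}b)\wedge c\big\rangle=0\qquad\text{for all }c.\tag{3.6}$$

At most $D$ points of $Y'$ can be the support of a nonzero element of $\operatorname{im}(\operatorname{ev})$. At any other point $y\in Y'$, the component $\rho_y$ is arbitrary. By (3.5), the values of the forms $u_\rho$ then fill $\Lambda^+\otimes\mathfrak k$ at all points of a punctured neighbourhood of $y$.

Place $\Omega$ in that neighbourhood. Then (3.6) gives $\nabla B+\operatorname{ad}b=0$. The skew-symmetric part of this equation says that $b=d_A\gamma$ on $\Omega$.

*Step 2: $(b,\omega)=0$.* By analyticity, the solution $\gamma$ of $d_A\gamma=b$ continues along every path in $M\setminus\{z\}$. Two branches differ by a local parallel section, which vanishes because $F$ has rank three on a dense set. So $\gamma$ is single-valued. Integration along rays shows that it grows at most like a power of $1/r$ at $z$, so it extends as a distribution.

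Subtracting $d_A\gamma$ from $b$, we obtain $b'$ supported at $z$ with $d_A^+b'=\omega\circ\mathcal J_R^+$. Choose such a $b'$ of least order $l$, and suppose $\omega\ne0$. Let $b_l(\xi)$ be the leading symbol of $b'$.

If $(\xi\wedge b_l)^+=0$, then $\xi\wedge b_l=0$, since a real decomposable ASD form vanishes. In that case $b_l$ is divisible by $\xi$, and we could lower $l$ by subtracting a $d_A$-exact term. So $d_A^+b'$ has order $l+1$. Its leading part is $d^+$ of a distribution supported at $z$, and hence annihilates the closed SD polynomial forms of degree $l+1$. But the leading part of $\omega\circ\mathcal J_R^+$ is nonzero on these forms, by the surjectivity of each $J_k$.

This contradiction gives $\omega=0$. Then $b$ is smooth, $d_A$-exact and coclosed, so $b=0$. ∎

### 3.4. Balanced configurations

For a regular pair, consider the function $\phi(y,\eta')=\langle F^-(y),\eta'\rangle$ on the seven-manifold $\mathcal O$. For $(y_j,\eta_j)\in\mathcal O$, put $\ell_j(b)=\langle d_Ab(y_j),\eta_j\rangle$.

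**Definition 3.4.** Points $(y_j,\eta_j)\in\mathcal O$ with distinct $y_j$, and weights $w_j>0$, for $1\le j\le n$, form a *balanced configuration* if:

* **(B1)** each $(y_j,\eta_j)$ is a nondegenerate critical point of $\phi$ with value zero, and $F^-(y_j)\ne0$;
* **(B2)** the $\ell_j$ span $H^*$, and $\sum w_j\ell_j=0$ on $H$;
* **(B3)** the $n$ critical values define a submersion on the space of nearby pairs.

We write $V=\{w\in\mathbb R^n:\sum w_j\ell_j|_H=0\}$.

By (B1), the $\ell_j$ vanish on $\operatorname{im}d_A$. So if $A$ is ASD and $w\in V$, formula (3.4) with $\rho_{y_j}=w_j\eta_j$ defines a form $u_w$.

**Lemma 3.5.** *Let $\{y_j\}$ be a controlled zero set, and let $\eta_j\in\mathcal O_{y_j}$ be arbitrary. Then* (B1) *and* (B3) *hold after an arbitrarily $C^\infty$-small perturbation of the pair.*

*Proof.* We can prescribe any small values of $J_0,J_1,J_2$ at each $y_j$. Choose frames in which $\eta_j=\eta$.

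The map $J_2\mapsto\langle J_2,\eta\rangle$ is onto the harmonic quadratic forms, because its image is a nonzero SO(4)-submodule. Choose a small $J_2$ for which this form is nondegenerate. Set $J_1=0$. Take $J_0$ to be a much smaller symmetric, traceless, invertible matrix.

Then $(y_j,\eta_j)$ is critical with value zero. The Hessian is block diagonal, with blocks proportional to $\langle J_2,\eta\rangle+O(|J_0|)$ and to $J_0$. This gives (B1). The control of $J_0$ persists and gives (B3). ∎

## 4. Gluing at a balanced configuration

**Theorem 4.1.** *Let $(g,A)$ be a regular pair of charge $\kappa$, with a balanced configuration of $n$ points and weights $w^0$. For small $t>0$ there is a family of unfoldable pairs $(g_{t,w},A_{t,w})$, depending continuously on $w$ in a fixed neighbourhood of $w^0$ in $V$. They have the same $w_2$, charge $\kappa-n$ and Morse index at least $n$. As $t\to0$, uniformly in $w$:*

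1. *$g_{t,w}\to g$ in $C^\infty$, and $\mathcal E(A_{t,w})\to\mathcal E(A)$;*
2. *if $A$ is ASD and $z\notin\{y_j\}$, then $t^{-1}\mathcal J_R^+F^+_{A_{t,w}}\to\frac{\pi^2}2\mathcal J_R^+u_w$ at $z$.*

The proof occupies §§4.1–4.5. We write $O(t^{a-})$ for a quantity which is $O(t^{a'})$ for every $a'<a$. We will use the following consequence of the interpolation inequalities.

**(I)** If a function of finitely many parameters is $O(t^{a-})$ in $C^0$, and its derivatives of each order are bounded uniformly in $t$, then it is $O(t^{a-})$ in every $C^k$.

### 4.1. Approximate solutions

Let $A_{\alpha,\theta}$ be the connections (2.2) for the metrics $g_\theta=g[\theta]$, and put $\phi_j=\langle F^-_{A_{\alpha,\theta}}(y_j),\eta_j\rangle$. By (B3) and the definition of $V$, we may let $\theta$ range over a finite-dimensional space $\Theta$ of smooth sections such that
$$\Theta\to V^*,\qquad\theta\mapsto\Big(w\mapsto\sum w_j\,\partial_\theta\phi_j\Big),\quad\text{is an isomorphism.}\tag{4.1}$$
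Our parameters are $\theta$ and $\xi=(\alpha,(y_j,\eta_j,w_j)_j)$, where $w\in\mathbb R^n$ is now unconstrained. They range over a small neighbourhood of the given *central* values, independent of $t$.

Near each central point, fix a section of $P$ and a $g_\theta$-orthonormal frame $e$ in which the central $\eta_j$ is $\eta$. Use the chart $x\mapsto\exp_{y_j}(e(xq_j))$, where $|q_j|^2=w_j$ and $q_j/|q_j|$ rotates $\eta$ to $\eta_j$. Over this chart use the radial trivialization of $A_{\alpha,\theta}$.

Choose automorphisms $\varphi$ of $P$, covering diffeomorphisms, which carry the central charts and trivializations to these. We take them smooth in the parameters, and equal to the identity at the central values and outside small balls. Put $\hat g=\varphi^*g_\theta$ and $\hat A=\varphi^*A_{\alpha,\theta}$. In the fixed central charts,
$$\hat g=w_j\big(|dx|^2+O(r^2)\big),\qquad\hat A=O(r),\qquad\langle F^-_{\hat A}(0),\eta\rangle=w_j\phi_j .$$

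Let $\chi$ be a fixed radial cutoff, equal to $1$ near the origin of each chart. Let $\nu$ be a cutoff at scale $\lambda=\sqrt t$, equal to $0$ for $r\le\lambda$ and to $1$ for $r\ge2\lambda$. Define
$$A'=\nu\hat A+\chi\beta$$
in the charts, and $A'=\hat A$ elsewhere. This is a smooth connection on a bundle with the same $w_2$ and charge $\kappa-n$.

Let $A^0$ be the central value of $A'$, and put $\|a\|^2=\|\nabla_{A^0}a\|_2^2+\|a\|_2^2$. By the Kato and Sobolev inequalities, $\|a\|_4\le C\|a\|$ uniformly in $t$. Below, $\mathcal E$ and $F^\pm$ are taken with respect to $\hat g$.

**Lemma 4.2.** *With $\Phi=-\pi^2\sum w_j\phi_j$, we have*
$$F_{A'}=F_{\hat A}+F_{\chi\beta}+O_{L^2}(t^{1-}),\qquad F^-_{A'}=F^-_{\hat A}+O_{L^2}(t^{1-}),\tag{4.2}$$
$$\|d\mathcal E(A')\|=O(t^{1-}),\qquad\mathcal E(A')=\mathcal E(\hat A)+t\Phi+O(t^{2-}).$$

*Proof.* Both remainders in (4.2) are pointwise $O(t/(r^2+t))$, which gives (4.2). Call the second remainder $f$.

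In $d\mathcal E(A')b=2\langle F_{A'}^-,d_{A'}b\rangle$, we may replace $F_{A'}^-$ by $\nu F^-_{\hat A}$ at a cost of $O(t^{1-})\|b\|$. Since $d_{\hat A}^*F^-_{\hat A}=0$, we have
$$|d_{A'}^*(\nu F_{\hat A}^-)|\le Ct(r+\lambda)^{-3}.$$
This is $O(t^{1-})$ in $L^{4/3}$, which proves the bound on $d\mathcal E$.

Next,
$$\mathcal E(A')=\mathcal E(\hat A)+2\int_{r\ge2\lambda}\langle F_{\hat A}^-,f\rangle+O(t^{2-}),$$
and on this region $f=\big(d_{\hat A}(\chi\beta)+\frac12\chi^2[\beta\wedge\beta]\big)^-$. Integration by parts turns the first summand into a boundary term.

In the two resulting terms, replace $\hat g$ by the flat metric and $F^-_{\hat A}$ by its value $\mu$ at the origin. This costs $O(t^{2-})$, because the linear Taylor terms cancel under $x\mapsto-x$. Undoing the integration by parts, and using that $F_\beta$ is SD, we are left with
$$\int_{r\ge2\lambda}\langle\mu,F_{\chi\beta}\rangle=\int\langle\mu,d\chi\wedge\beta\rangle+O(t^2)=-\frac{\pi^2}2\,t\,\langle\mu,\eta\rangle+O(t^2).\qquad∎$$

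### 4.2. Finite-dimensional reduction

Fix a small $\epsilon>0$. We choose $\dim H+8n$ smooth forms $k_i$ of two kinds.

* Approximate an $L^2$-orthonormal basis of $H$, within $\epsilon$, by forms supported away from the central points.
* For each $j$, approximate an orthonormal basis of (2.5) at $t=1$, within $\epsilon$, by compactly supported forms. Shrink these to scale $\lambda$ in the $j$th chart, and normalize them in $L^2$.

Let $\mathcal X=\{a:\langle a,k_i\rangle_{L^2}=0\text{ for all }i\}$, and define
$$\Psi(\xi,\theta,a)=\mathcal E(A'+a)+\tfrac12\|d_{A^0}^*a\|_2^2 .$$
The last term and $\mathcal X$ are defined with the central metric, so they do not depend on the parameters. All derivatives of $\Psi$ are bounded uniformly in $t$, for bounded $a$. This holds because parameter derivatives of $\hat A$ are $O(r)$, while $|d\nu|+|\beta|\le C/r$.

**Lemma 4.3.** *At the central parameters and $a=0$, the Hessian $Q$ of $\Psi$ in $a$ is invertible on $\mathcal X$, uniformly for small $t$.*

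*Proof.* Otherwise there are $t\to0$ and $a_t\in\mathcal X$, with $\|a_t\|=1$, such that $Q(a_t,\cdot)\to0$ on $\mathcal X$. Pass to weak limits on $M$ and, after dilation, on each copy of $\mathbb R^4$.

Each limit satisfies its constraints. It also annihilates, under the limiting form, all test forms satisfying those constraints; here we use that points have zero capacity. The kernel of the limiting form is $H$ on $M$, and is (2.5) on $\mathbb R^4$. In both cases the kernel is complementary to the constrained subspace. So every limit lies in the kernel, and hence vanishes.

The Weitzenböck formula gives
$$Q(a_t,a_t)=\|\nabla_{A^0}a_t\|_2^2+O\Big(\int\Big(1+\frac t{(r^2+t)^2}\Big)|a_t|^2\Big).$$
The last integral tends to zero, by Rellich's theorem and the uniform $L^4$ bound. Hence $\|a_t\|\to0$, a contradiction. ∎

The implicit function theorem now gives a critical point $a(\xi,\theta)=O(t^{1-})$ of $\Psi$ on $\mathcal X$, with uniformly bounded parameter derivatives. It is smooth by elliptic regularity. Put $\tilde A=A'+a$, which also satisfies (4.2), and let $e(\xi,\theta)$ be the critical value. By Lemma 4.2 and (I),
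$$e=\mathcal E(\hat A)+t\Phi+O(t^{2-})\quad\text{in every }C^k.\tag{4.3}$$
Here $\mathcal E(\hat A)$ depends only on $\theta$.

**Lemma 4.4.** *We have $\|d_{\tilde A}F^-_{\tilde A}\|_2\le C\lambda^{-1}|\partial_\xi e|$. In particular, critical points of $e(\cdot,\theta)$ give pairs.*

*At such a point, $\partial_\xi^2e$ and the Hessian of $\mathcal E$ modulo gauge have isomorphic kernels. Along curves of critical points, their derivatives on these kernels agree. The index of the second form is at least that of the first.*

*Proof.* Let $G$ be the $L^2$-gradient of $\mathcal E$ at $\tilde A$, and let $\omega=d_{A^0}^*a$. Then
$$G+d_{A^0}\omega=\sum c_ik_i,\qquad G\perp\operatorname{im}d_{\tilde A}.\tag{4.4}$$
We have $\|\gamma\|_4\le C\|d_{A^0}\gamma\|_2$ uniformly in $t$, since otherwise a limit would give a nonzero $A$-parallel section. The same holds for $\tilde A$, which is $L^4$-close to $A^0$. In particular $\tilde A$ is irreducible.

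Each $k_i$ is $O(\epsilon)$-close in $L^2$ to a form of one of two types. The first is $\nu\zeta$ with $\zeta\in H$. The second is $\chi\zeta$, with $\zeta$ in (2.5) and $|\zeta|\le C\lambda(r+\lambda)^{-3}$. Applying $d_{\tilde A}^*$ to either gives a term which is small in $L^{4/3}$. After shrinking $t$ and the parameter neighbourhood, we therefore have
$$|\langle k_i,d_{\tilde A}\gamma\rangle|\le C\epsilon\|d_{\tilde A}\gamma\|_2 .\tag{4.5}$$
Pairing (4.4) with $d_{\tilde A}\omega$ gives $\|d_{A^0}\omega\|_2\le C\epsilon|c|$.

A variation $\dot\xi$ changes $\varphi$ by a vector field $X$ on $M$. By diffeomorphism invariance,
$$\partial_{\dot\xi}e=\langle G,v(\dot\xi)\rangle,\qquad v(\dot\xi)=-\iota_XF_{\tilde A}+\nu\,\partial_{\dot\xi}\hat A .$$
We compute $v$ in $L^2$, modulo $\operatorname{im}d_{\tilde A}$. For variations of $\alpha$, it is close to the corresponding element of $H$. For the other variations, $\partial_{\dot\xi}\hat A=\iota_XF_{\hat A}+d_{\hat A}\gamma$. Subtract $d_{\tilde A}(\nu\gamma)$ and use (4.2).

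* For variations of $y_j$, we have $X=b+O(r)$ and $\gamma=O(1)$. Then $v\equiv-\chi\,\iota_bF_\beta+O(\lambda)$, and the main term has norm of order $1$.
* For variations of $q_j$, we have $X=xq$ and $\gamma=O(r^2)$. Then $v\equiv-\chi\,\iota_XF_\beta+O(t^{1-})$, and the main term has norm of order $\lambda$.

So there is a basis $\dot\xi_i=O(\lambda^{-1})$ with $v(\dot\xi_i)\equiv k_i+O(\epsilon)$. It follows that $\partial_{\dot\xi_i}e=c_i+O(\epsilon|c|)$, which proves the estimate. At a critical point, $c$, $G$ and $\omega$ all vanish.

At such a point, the Hessian of $\Psi$ in $(\xi,a)$ is
$$\operatorname{Hess}\mathcal E\big(v(\dot\xi)+\dot a\big)+\|d_{A^0}^*\dot a\|_2^2 .$$
The map $(\dot\xi,\dot a)\mapsto\big([v(\dot\xi)+\dot a],\,d_{A^0}^*\dot a\big)$, with $\dot a\in\mathcal X$ smooth, is a bijection onto $(\Omega^1/\operatorname{im}d_{\tilde A})\times\Omega^0$. Indeed, given an element of the target, each $\dot\xi$ determines a unique 1-form $\dot a$. The condition $\dot a\in\mathcal X$ is then a square linear system for $\dot\xi$, whose matrix is $1+O(\epsilon)$ by (4.5).

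Finally, $\partial_\xi^2e$ is the Schur complement of this Hessian. The remaining claims follow. ∎

### 4.3. Solving the reduced problem

From now on $w$ denotes the $V$-component of the weights, and $w^\perp$ the other component. Put $\zeta=(\alpha,(y_j,\eta_j)_j,w^\perp)$.

At $\theta=0$, the central value $\zeta^0$ is a critical point of $\Phi$, with value zero, for every $w$. It is nondegenerate in $\zeta$. To see this, eliminate $(y_j,\eta_j)$ using (B1). The remaining Hessian in $(\alpha,w^\perp)$ has the form $\left(\begin{smallmatrix}*&\ell\\ \ell^{T}&0\end{smallmatrix}\right)$, and $\ell$ is invertible by (B2).

By (4.3), we can therefore solve $\partial_\zeta e=0$ for $\zeta=\zeta(w,\theta)$. Let $\tilde e(w,\theta)$ be the resulting value of $t^{-1}(e-\mathcal E(\hat A))$. In every $C^k$,
$$\tilde e(w,\theta)=-\pi^2\sum w_j\,\partial_\theta\phi_j+R_2(w,\theta)+O(t^{1-}),\tag{4.6}$$
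where $R_2$ is smooth, independent of $t$, and $O(|\theta|^2)$.

By (4.1), the equation $\partial_w\tilde e=0$ has a unique small solution $\theta(w)=O(t^{1-})$. This defines the pairs $(g_{t,w},A_{t,w})$, and assertion (1) is clear. Invertibility of $\partial_\theta\partial_w\tilde e$ gives condition (a) of Definition 2.1. The Hessian of $\Phi$ in each $\eta_j$ is traceless and nonzero, so the index is at least $n$.

### 4.4. The field far from the bubbles

Suppose that $A$ is ASD, and choose the balls of §4.1 to miss a neighbourhood of $z$. Let $\psi$ be an SD test form supported in that neighbourhood. Solve $d_{\hat A}^+b=\psi$ with $\|b\|_{C^2}\le C\|\psi\|_{C^2}$.

After adding a $d_{\hat A}$-exact form, we may assume that $b=\frac12\iota_xN_j+O(r^2)$ in the $j$th chart, where $N_j=d_{\hat A}b(0)$. Let $\nu_\varrho$ be a cutoff like $\nu$, at scale $\varrho=t^{1/3}$. The Yang–Mills equation gives
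$$0=\langle F^+_{\tilde A},\psi\rangle+\langle F^+_{\tilde A},d\nu_\varrho\wedge b\rangle+\big\langle F^+_{\tilde A},\nu_\varrho[(\chi\beta+a)\wedge b]\big\rangle .$$
By (4.2), the last term is $O(t^2\varrho^{-2}+t^{2-})$. Up to an error $O(t\varrho+t^2\varrho^{-2})$, the middle term is
$$\sum_jt\int\big\langle K_\eta,\,d\nu_\varrho\wedge\tfrac12\iota_xN_j\big\rangle=-\frac{\pi^2}2\,t\sum_j\langle\eta,N_j\rangle .$$
All these errors are $O(t^{4/3})\|\psi\|_{C^2}$.

Comparing with (3.4), we find that $t^{-1}F^+_{\tilde A}\to\frac{\pi^2}2u_w$ near $z$ as distributions, with a uniform bound in the dual of $C^2$. Near $z$, the connection $\tilde A$ is Yang–Mills, is in Coulomb gauge, and converges to $A$ in $W^{1,2}$. So it converges smoothly. Interior estimates for $d_{\tilde A}F^+_{\tilde A}=0$ then give smooth convergence of $t^{-1}F^+_{\tilde A}$. This proves assertion (2).

### 4.5. Unfolding the Hessian

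The leading term of (4.6) is linear in $w$, so it says nothing about $\partial_w^2\tilde e$. We obtain condition (b) from a variation of the metric at the scale of the bubbles.

Fix $w_*$ and $\theta_*=\theta(w_*)$. Let $w$ vary, with $\zeta=\zeta(w,\theta_*)$. Then $\zeta-\zeta^0=O(t^{1-})$ in every $C^k$, and $\partial_\xi e=O(t^{2-})$. By Lemma 4.4,
$$\|d_{\tilde A}F^-_{\tilde A}\|_2=O(\lambda^{3-}).$$

Let $\mu_j$ be the central value of $F_A^-(y_j)$. By (B1), it is symmetric, traceless and nonzero. In the $j$th chart, let $f$ be $F^-_{\tilde A}$ minus the $\hat g$-ASD part of $w_jU_{\mu_j}$. On the ball $r\le\varrho:=\lambda^{2/3}$, equations (4.2) and (2.6) give
$$\|f\|_2=O(\varrho^3+t^{1-}),\qquad\|d_{\tilde A}f\|_2=O(\lambda^{3-}+\varrho^3+\varrho\,t^{1-}).$$

The Weitzenböck formula on ASD forms involves the bundle curvature only through $F^-_{\tilde A}$, which is small in $L^2$ on this ball. Hence $\|\psi\|_4\le C\|d_{\tilde A}\psi\|_2$ for ASD forms $\psi$ supported there. Applying this to a cutoff of $f$ gives
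$$\|f\|_{L^4(r\le\varrho/2)}=O(\varrho^2+t^{1-}/\varrho)=O(\lambda^{4/3-}).$$
By Hölder's inequality, for each fixed $L$,
$$\|f\|_{L^2(r\le L\lambda)}=O(t^{7/6-}).\tag{4.7}$$

Let $\Sigma_j(\hat x)\in\operatorname{Hom}(\Lambda^-,\Lambda^+)$ be the contraction over $\mathfrak g$ of $\hat x^{-1}(dx\wedge d\bar x)\hat x$ with $\mu_j$. It is nonzero. Choose a nonzero bump function $\tau\ge0$ supported in $(0,\frac12\min_jw^0_j)$. In the undilated normal coordinates belonging to $w_*$, define
$$h_*=\sum_j\tau(r^2/t)\,\Sigma_j(\hat x).$$
This is a fixed variation of the metric on $M$.

For fixed $t$, the reduction extends to metrics perturbed by $\sigma h_*$, for small $\sigma$, with the same $A'$. By (2.1), (4.2) and (4.7),
$$\partial_\sigma\tilde e(w,\theta_*)=\sum_jc_j\int_0^\infty\tau(s)\,\frac{w_js^2}{(s+w_j)^3}\,ds+O(t^{1/6-}),\qquad c_j>0.\tag{4.8}$$
The centres $y_j$ move by only $O(t^{1-})\ll\lambda$ in every $C^k$. So $\varphi^*h_*$ has uniformly bounded $w$-derivatives in $L^\infty$. We can thus apply (I) to $t\,\partial_\sigma\tilde e$, and (4.8) holds in $C^2$. Since
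$$\partial_{w}^2\,\frac{w}{(s+w)^3}=\frac{6(w-s)}{(s+w)^5},$$
the form $\partial_w^2\partial_\sigma\tilde e$ is uniformly positive definite on $V$.

Choose $\theta(\sigma)$ so that $w_*$ remains critical. By (4.1) and (4.8), $\theta'(0)=O(1)$. By (4.6), $\partial_\theta\partial_w^2\tilde e=O(t^{1-})$ at $\theta_*$. So the derivative of $\partial_w^2\tilde e$ along this curve of pairs is positive definite. By Lemma 4.4, condition (b) holds. This completes the proof of Theorem 4.1. ∎

### 4.6. Proof of Theorem 1

Openness follows from the implicit function theorem. For density, let $\mathcal U$ be a nonempty open set of metrics. We may assume that it is open in the $C^m$ topology for some $m\ge5$. Put $R=2m+4$. All perturbations below are small enough to stay in $\mathcal U$.

*The background.* Lemma 3.1 gives a regular ASD pair with metric in $\mathcal U$, with $w_2=w_2(P)$, with large charge $\kappa_0$, and with an $R$-special zero. Its curvature has rank three at some points near this zero. Let $D$ be as in (3.3).

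By Proposition 3.2, we may pass to a pair with a controlled zero set consisting of $2D$ disjoint blocks of $D+1$ points. Choose $z$ outside this set. By Proposition 3.3, we may assume that $\operatorname{ev}$ is injective for each block.

*Balancing.* Since $\mathcal O_y$ positively spans, for each block the functionals
$$(b,\omega)\mapsto\langle d_Ab(y),\eta'\rangle,\qquad y\text{ in the block},\quad\eta'\in\mathcal O_y,$$
positively span $\mathcal H^*$. Choose a basis $\ell_1,\dots,\ell_D$, taking one functional from each of the first $D$ blocks.

Bárány's theorem [Ba] states that a vector of $\mathbb R^D$ which lies in the positive hull of each of $D$ sets lies in the positive hull of $D$ vectors, one from each set. Apply it to $-\sum\ell_i$ and the remaining blocks. We obtain $n\ge D$ functionals $\ell_j$, at distinct points, which positively span $\mathcal H^*$. This property is open, so it survives the perturbation of Lemma 3.5.

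Thus $w\mapsto\sum w_j\ell_j$ is onto $\mathcal H^*$, and vanishes at a positive vector $w^0$. In particular, we have a balanced configuration. For $w\in V$ and $(b,\omega)\in\mathcal H$, formula (3.4) gives
$$\sum w_j\ell_j(b)=\omega(\mathcal J_R^+u_w).$$
So $w\mapsto\mathcal J_R^+u_w$ maps $V$ onto $\mathcal W^+$, and vanishes at $w^0$.

*First gluing.* Apply Theorem 4.1. By assertion (2) and Brouwer's theorem, for small $t$ there is a $w$ such that $F^+_{A_{t,w}}$ has an $R$-special zero at $z$. This pair is unfoldable, and has charge $\kappa_0-n$.

*Second gluing.* The number
$$n'=\kappa(P)-\kappa_0+n$$
is an integer. By (3.3), $n'\ge7\kappa_0-C$, where $C$ depends only on $M$ and $P$. So $n'>0$ for large $\kappa_0$.

Reverse the orientation. Proposition 3.2 gives a nondegenerate pair with $n'$ controlled zeros of $F^+$. Now $H=0$, so (B2) is vacuous, and Lemma 3.5 gives a balanced configuration. Theorem 4.1 produces an unfoldable pair whose charge, in the original orientation, is
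$$\kappa_0-n+n'=\kappa(P).$$
It has the same $w_2$ as $P$, so it lives on $P$. Perturb it to a nondegenerate pair.

The index of this pair is at least $n'$. Moreover, $\|F^+\|^2$ is close to $8\pi^2n$, and $\|F^-\|^2$ is close to $8\pi^2(\kappa_0+n')$. All three exceed $N$ if $\kappa_0$ is large. This proves density.

For the last statement, intersect over the countably many bundles and over $N\in\mathbb N$. Connections on an SU(2)-bundle are the same as connections on its adjoint SO(3)-bundle. ∎

## 5. Examples

### 5.1. Other structure groups

We prove Corollary 2(1). Let $T\subset G$ be a maximal torus. The obstruction class of a $G$-bundle $P$ lies in $H^2(M;\pi_1G)$, and it lifts to $H^2(M;\pi_1T)$. Indeed, the obstruction to lifting is a torsion class in a sum of copies of $H^3(M;\mathbb Z)\cong H_1(M;\mathbb Z)$, and it vanishes if $\pi_1T\to\pi_1G$ splits. Since $\pi_2G=0$, the bundle $P$ differs from one induced by a $T$-bundle by an element of $\pi_3G$.

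Let $L$ be generated by $T$ and one long root subgroup in each simple factor. Then $\pi_3L\to\pi_3G$ is onto, so $P$ reduces to $L$. The Lie algebra of $L$ is $\mathbb R^k\oplus\mathfrak{su}(2)^l$, with $l\geq1$.

An $L$-connection therefore consists of an abelian connection and $l$ connections on SO(3)-bundles. Make the first Yang–Mills by Hodge theory, and the others by Theorem 1. The induced $G$-connection is Yang–Mills. ∎

### 5.2. Transitive algebroids (possibly non-integrable case)

We prove Corollary 2(2). Here the connection triples of [Gr] are the splittings of the anchor, (YM.I) reads $(d^\nabla)^*F=0$, and (YM.II) is vacuous. The isotropy bundle splits orthogonally as $\mathfrak z\oplus\mathfrak s$, where $\mathfrak z$ is the centre and $\mathfrak s=[\mathfrak k,\mathfrak k]$.

Changing the splitting by a $\mathfrak z$-valued form changes only the central part of $F$. It does so by an arbitrary exact form with values in the flat orthogonal bundle $\mathfrak z$. So this part can be made harmonic.

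Changing the splitting by $\mathfrak s$-valued forms leaves the central part fixed, and produces every connection on the SO(3)-frame bundle of $\mathfrak s$. By transitivity, the metric on $\mathfrak s$ is a constant multiple of the standard one. Theorem 1 now applies. ∎

### 5.3. An intransitive algebroid without solutions

Let $P\to S^4$ be nontrivial, and regard $\mathfrak k=\operatorname{ad}P$ as a Lie algebroid with zero anchor. Let $f$ be the height function. The fibre metric $e^f|\cdot|^2$ is ad-invariant, connection triples are connections on $P$, and the action of [Gr] is $\int e^f|F|^2$.

**Proposition 5.1.** *This action has no critical points for any metric sufficiently $C^\infty$-close to the round one.*

*Proof.* We use an identity of Kazdan–Warner type. Let $X$ be the round gradient of $f$, which is conformal, and let $r$ be the distance to the nearer pole. Pull back $g$ and $f$ by a diffeomorphism close to the identity which matches normal coordinates at both poles.

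Then $Xf\ge cr^2$. The trace-free part of $L_Xg$ is at most $\epsilon r^2$, where $\epsilon\to0$ as $g$ approaches the round metric. At a critical point, diffeomorphism and conformal invariance give
$$0=\int e^f\big(Xf+O(\epsilon r^2)\big)|F|^2 .$$
Hence $F=0$, which is impossible on $P$. ∎

## 6. Related questions

The proof changes the metric at each stage, and it does not decide whether Theorem 1 has an analogue for *every* metric. Proposition 5.1 shows that an argument for all metrics would have to fail in the presence of a positive weight. The solutions of Corollary 2(1) are reducible when $G$ has rank greater than one, and we do not address the existence of irreducible solutions for such groups.
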